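# Branching Linear Loops: Algebraic Invariants in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The strongest algebraic invariant of a loop is the Zariski closure of its reachable states. Ait El Manssour, Kenison, Shirmohammadi, and Varonka compute it in polynomial space for rational loops with a single linear update. For loops that choose among several invertible updates, the best previous bound is a tower of exponentials.

We give a deterministic polynomial-time algorithm for both classes. The dimension and the number of updates are unbounded, and the updates need not commute. The output is a polynomial system with auxiliary variables. The main ingredient is a polynomial-time algorithm for the Lie algebra of the Zariski closure of an arbitrary finitely generated subgroup of $\mathrm{GL}_d(\mathbb Q)$. Equations in the program variables alone can require exponentially many monomials. We compute such equations in polynomial space, and in polynomial time when the dimension is fixed.

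## 1 Introduction

A polynomial equation that holds throughout the execution of a loop certifies that every state violating it is unreachable. Together, these equations define the strongest algebraic invariant of the loop. This invariant is computable for all affine programs [15], but the cost of computing it is much less well understood.

With several invertible updates, the task amounts to computing the Zariski closure of a finitely generated matrix group. Derksen, Jeandel, and Koiran [10] gave the first algorithm. The best complexity bound we know of is the tenfold exponential bound of Nosan et al. [21]. A recent algorithm of de Graaf [9] avoids Gröbner bases and is aimed at practical computation.

Ait El Manssour, Kenison, Shirmohammadi, and Varonka [1] study *simple* loops, which have one update. Their main theorem computes the invariant in PSPACE, and in polynomial time for fixed dimension. Their bottleneck is finding the multiplicative relations among eigenvalues, a problem since placed in polynomial time by Combot [7]. They propose commuting invertible updates as the next case to study.

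We obtain polynomial time for simple loops and for all loops with invertible updates, commuting or not. Below, $\pi$ is the projection onto the program variables $\boldsymbol x$.

**Theorem 1.1.** *Let $\langle M_1,\dots,M_k;\boldsymbol\alpha\rangle$ be a rational loop with orbit $\mathcal O$, where $k=1$ or all $M_i$ are invertible. In deterministic polynomial time one can compute $\dim\overline{\mathcal O}$ and a finite set $S\subseteq\mathbb Q[\boldsymbol x,\boldsymbol y]$ such that*
$$\mathcal O\subseteq\pi(V(S))\subseteq\overline{\mathcal O}.$$
*If $k=1$, then $\pi(V(S))=\overline{\mathcal O}$.*

In both cases, a polynomial in $\boldsymbol x$ vanishes on all reachable states if and only if it vanishes on $V(S)$. The rational system of [1] also defines the invariant by projection. There the auxiliary variables stand for eigenvalues, whereas here they also stand for group parameters and binary choices. Example 5.2 shows that sparse equations without auxiliary variables cannot be produced in polynomial time.

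In view of [7], the main novelty is the case $k\ge2$. The table summarises the results.

| Updates | Output | Previous bound | This paper |
|---|---|---|---|
| one | system with auxiliary variables | PSPACE [1] (see also [7]) | PTIME |
| several, invertible | system with auxiliary variables | tenfold exponential [21] | PTIME |
| several, invertible | Lie algebra of the group closure | tenfold exponential [21] | PTIME |
| several, invertible | equations in $\boldsymbol x$ alone | tenfold exponential [21] | PSPACE; PTIME for fixed $d$ |

## 2 Overview of Main Results

This section fixes notation and outlines the algorithms. The published results we use are stated in Appendix A, with labels (G1)–(G5) and (A1)–(A6).

**Linear Loops.** A rational loop consists of matrices $M_1,\dots,M_k\in\mathbb Q^{d\times d}$ and a vector $\boldsymbol\alpha\in\mathbb Q^d$. Each iteration applies one of the $M_i$, chosen nondeterministically. The *orbit* $\mathcal O$ is the set of vectors $w\boldsymbol\alpha$, where $w$ is a possibly empty product of the $M_i$. We write $s\ge\max(2,d,k)$ for the bit length of the input. Zero sets $V(S)$ and Zariski closures are taken over $\overline{\mathbb Q}$.

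**Algebraic Groups.** When the $M_i$ are invertible, let $\Gamma$ be the group they generate and let $G$ be its closure in $\mathrm{GL}_d(\overline{\mathbb Q})$. Let $G^\circ$ be the identity component of $G$, and $\mathfrak g$ its Lie algebra. Then
$$G=\Gamma G^\circ\qquad\text{and}\qquad\overline{\mathcal O}=\overline{G\boldsymbol\alpha}.$$
The space $\mathfrak g$ has a rational basis and determines $G^\circ$. We use the same symbol for a rational subspace and its $\overline{\mathbb Q}$-span. The group $\Gamma$ acts on matrices by $\mathrm{Ad}(\gamma)X=\gamma X\gamma^{-1}$, and $\mathrm{ad}(X)Y=[X,Y]$. A *module* is a $\mathbb Q\Gamma$-module.

### 2.1 The Identity Component

Our main technical result is the following.

**Theorem 2.1.** *Given $M_1,\dots,M_k\in\mathrm{GL}_d(\mathbb Q)$, a basis of $\mathfrak g$ is computable in deterministic polynomial time.*

For example, one can decide in polynomial time whether the closures of two finitely generated rational matrix groups have the same identity component.

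The difficulty is that $G$ can have exponentially many components, so we cannot enumerate them to obtain generators of $\Gamma\cap G^\circ$. Instead, one linear system gives a Lie algebra $\mathfrak l$ in which $\mathfrak g$ is an ideal. We then identify this ideal in three steps. Finiteness tests determine its semisimple part. Its central torus and its unipotent radical are each found by computing the translations in a group of affine maps.

**Related Work: Group Closure.** De Graaf [9] also represents $G^\circ$ by its Lie algebra, and in addition lists an element of every component. Rivin [22] tests Zariski density in a *given* semisimple group by checking that the adjoint action is irreducible and that the group is infinite. Section 3.2 builds on that idea, with $\mathfrak l$ replacing the given ambient group. The finiteness test is due to Babai, Beals, and Rockmore [3].

### 2.2 Algebraic Invariant Generation

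To pass from $\mathfrak g$ to equations, we write $G^\circ$ as a short product of one-parameter groups whose weights have polynomially many bits. This proves Theorem 1.1. It also gives a singly exponential degree bound, which extends the PSPACE and fixed-dimension bounds of [1] to any number of invertible updates.

**Proposition 2.2.** *For a loop as in Theorem 1.1, $\overline{\mathcal O}$ is the zero set of polynomials in $\mathbb Q[\boldsymbol x]$ of degree $s^{O(d^5)}$. Such polynomials are computable in polynomial space, and also in time $s^{O(d^6)}$.*

**Related Work: Invariant Generation.** The combination of Schreier generators with Masser's bound comes from [21]. We apply it to a congruence subgroup, using the classical fact that the eigenvalues of its elements generate torsion-free groups. The degree bound of [21] is an eightfold exponential in $d$, though it applies to generators of the vanishing ideal, while ours applies to equations for the set. The passage from a degree bound to linear algebra follows Müller-Olm and Seidl [20]. The toric description for a single matrix comes from [1, 12].

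## 3 Algebraic Closure of Matrix Groups

In this section we prove Theorem 2.1. Sections 3.2 and 3.3 treat reductive groups, and Section 3.4 lifts the result to the general case.

### 3.1 A Linear Relaxation

**Lemma 3.1.** *A basis for the linear span of a finitely generated rational matrix group is computable in polynomial time. If $\rho$ is an algebraic representation of $G$, the span of $\rho(\Gamma)$ contains $\rho(G)$ and $d\rho(\mathfrak g)$.*

*Proof.* The inverse of a matrix is a polynomial in that matrix, so positive words suffice. Start with the identity, and repeatedly add a product of a generator and a current basis element if it lies outside the current span. For $n\times n$ matrices this stops with at most $n^2$ words, each of length less than $n^2$.

The span of $\rho(\Gamma)$ is a Zariski-closed linear space. Hence it contains $\rho(G)$ and the tangent space of $\rho(G)$ at the identity. ∎

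Let $A$ be the span of $\Gamma$. With $\mathrm{Ad}$ and $\mathrm{ad}$ acting on all $d\times d$ matrices, define
$$\mathfrak l:=\{X\in A:\ \mathrm{ad}(X)\in\operatorname{span}\mathrm{Ad}(\Gamma)\}.$$

**Lemma 3.2.** *The space $\mathfrak l$ is a $\Gamma$-stable Lie algebra containing $\mathfrak g$, and is computable in polynomial time. Every submodule of $\mathfrak l$, including $\mathfrak g$, is an ideal of $\mathfrak l$.*

*Proof.* Both spans are associative algebras that are stable under conjugation by $\Gamma$. Thus $\mathfrak l$ is a $\Gamma$-stable Lie algebra. By Lemma 3.1 it contains $\mathfrak g$ and is the solution space of a computable linear system. A subspace stable under $\mathrm{Ad}(\Gamma)$ is stable under its span, and therefore under $\mathrm{ad}(\mathfrak l)$. ∎

We represent an affine map $w\mapsto Lw+v$ of a space $W$ by the matrix $\begin{pmatrix}L&v\\0&1\end{pmatrix}$, and write $[v]:=\begin{pmatrix}0&v\\0&0\end{pmatrix}$.

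**Lemma 3.3.** *Suppose that a group of affine maps stabilises a coset $w+W'$ of a subspace $W'$. If $[v]$ lies in the span of the group, then $v\in W'$.*

*Proof.* The group, and hence its span, preserves the linear space spanned by $(w,1)$ and $W'\times\{0\}$. The matrix $[v]$ sends $(w,1)$ to $(v,0)$. ∎

### 3.2 The Semisimple Part

Here and in Section 3.3, assume that the algebra $A$ is semisimple. By (G2), $G$ is reductive and $\mathfrak l$ is a direct sum of simple modules. These summands are ideals by Lemma 3.2, so distinct summands commute.

For a summand $\mathfrak a$, both $[\mathfrak a,\mathfrak a]$ and the solvable radical of $\mathfrak a$ are submodules. Hence $\mathfrak a$ is abelian or a semisimple Lie algebra. Consequently
$$\mathfrak l=\mathfrak z\oplus\mathfrak s_1\oplus\dots\oplus\mathfrak s_r,$$
where $\mathfrak z$ is the centre of $\mathfrak l$, and each $\mathfrak s_j$ is both a simple module and a semisimple Lie algebra.

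**Lemma 3.4.** *This decomposition is computable in polynomial time. Moreover,*
$$\mathfrak g=(\mathfrak g\cap\mathfrak z)\oplus\bigoplus_{j\in\mathcal I}\mathfrak s_j,$$
*where $\mathcal I$ is the set of $j$ for which $\mathrm{Ad}(\Gamma)|_{\mathfrak s_j}$ is infinite.*

*Proof.* Linear algebra gives $\mathfrak z$, the sum $\mathfrak s=[\mathfrak l,\mathfrak l]$ of the $\mathfrak s_j$, and the algebra of module endomorphisms of $\mathfrak s$. Such an endomorphism $\phi$ commutes with $\mathrm{ad}(\mathfrak s)$, so $\phi[X,Y]=[X,\phi Y]=[\phi X,Y]$. For two endomorphisms we obtain
$$\phi\phi'[X,Y]=[\phi X,\phi'Y]=\phi'\phi[X,Y].$$
Since $\mathfrak s=[\mathfrak s,\mathfrak s]$, the endomorphism algebra is commutative. Thus the modules $\mathfrak s_j$ are pairwise non-isomorphic, and the projections onto them are the primitive idempotents of that algebra. We compute these by (A2).

The module $\mathfrak g\cap\mathfrak s_j$ is $\mathfrak s_j$ or $0$. In the first case $[\mathfrak g,\mathfrak s_j]\ne0$. In the second case $[\mathfrak g,\mathfrak s_j]\subseteq\mathfrak g\cap\mathfrak s_j=0$, so $\mathfrak g$ projects to zero in $\mathfrak s_j$. Finally, $\mathrm{Ad}(\Gamma)|_{\mathfrak s_j}$ is finite exactly when the Lie algebra $\mathrm{ad}(\mathfrak g)|_{\mathfrak s_j}$ of its closure is zero. ∎

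The set $\mathcal I$ is computable in polynomial time by (A1). It remains to find $\mathfrak t:=\mathfrak g\cap\mathfrak z$.

### 3.3 The Central Torus

Let $C\subseteq A$ be the unital associative algebra generated by $\mathfrak z$. It is commutative and $\Gamma$-stable, and we compute it as in Lemma 3.1. Its nilradical is also $\Gamma$-stable, and so generates a nilpotent ideal of $A$. Since $A$ is semisimple, this nilradical is zero. By (A2) we can therefore compute a diagonalisable matrix $\theta$ with $C=\mathbb Q[\theta]$.

Let $\theta_1,\dots,\theta_m$ be the distinct eigenvalues of $\theta$. Let $V_a$ be the eigenspace of $\theta_a$, put $d_a=\dim V_a$, and compute a basis of $V_a$ over $\mathbb Q(\theta_a)$. The group $G$ normalises $C$ and thus permutes the $V_a$. Its action on $\bigoplus_a\bigwedge^{d_a}V_a$ is a representation $\delta$ by $m\times m$ monomial matrices.

To compute $\delta(M_i)$, write $M_i^{-1}\theta M_i=f_i(\theta)$ with $f_i$ a rational polynomial. Then $M_i$ maps $V_a$ onto the eigenspace of $f_i(\theta_a)$. The corresponding entry $\mu_{i,a}$ of $\delta(M_i)$ is the determinant of this map in the chosen bases. It lies in $\mathbb Q(\theta_a)$, a field of degree at most $d$, and is computable in polynomial time.

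Let $\mathcal M$ be the multiplicative group generated by the $\mu_{i,a}$. Lemma A.1 gives the space of their multiplicative relations. The quotient of $\mathbb Q^{km}$ by that space provides a homomorphism
$$\psi=(\psi_1,\dots,\psi_\ell):\mathcal M\to\mathbb Q^\ell,$$
with known values on the $\mu_{i,a}$, whose kernel is the finite torsion subgroup of $\mathcal M$.

For $\gamma\in\Gamma$, write $\delta(\gamma)=\operatorname{diag}(t)\,\Pi$ with $t\in\mathcal M^m$ and $\Pi$ a permutation matrix. Applying $\psi_j$ entrywise gives an affine action of $\Gamma$ on $\mathbb Q^m$:
$$\rho_j(\gamma):w\mapsto\Pi w+\psi_j(t).$$
By Lemma 3.1 we can compute
$$Y_j:=\{v\in\mathbb Q^m:[v]\in\operatorname{span}\rho_j(\Gamma)\},\qquad Y:=Y_1+\dots+Y_\ell.$$

**Claim 3.5.** *The Lie algebra of $\delta(G)$ is $Y$, viewed as a space of diagonal matrices.*

*Proof.* Let $\Gamma_0$ be the normal subgroup of finite index on which $\Pi=I$. Then $\rho_j(\Gamma_0)$ consists of translations. Let $W_j$ be the span of their vectors. Subtracting the identity from each translation shows that $W_j\subseteq Y_j$.

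Conversely, $W_j$ is stable under the linear parts $\Pi$, and $\Gamma$ acts on $\mathbb Q^m/W_j$ through the finite group $\Gamma/\Gamma_0$. This action fixes the barycentre of any orbit. Hence $\rho_j(\Gamma)$ stabilises a coset of $W_j$, and Lemma 3.3 gives $Y_j=W_j$.

It follows that $n\in\mathbb Z^m$ is orthogonal to $Y$ exactly when the character $t\mapsto\prod_at_a^{n_a}$ maps $\delta(\Gamma_0)$ into $\ker\psi$. Equivalently, the character has finite image on $\overline{\delta(\Gamma_0)}$, that is, it is trivial on the identity component. That component is the torus $\delta(G)^\circ$. The Lie algebra of a diagonal torus is the annihilator of the characters that are trivial on it. ∎

On $\mathfrak g$, the differential of $\delta$ is $X\mapsto(\operatorname{tr}X|_{V_a})_a$. It vanishes on commutators, so Lemma 3.4 and Claim 3.5 give $d\delta(\mathfrak t)=Y$. The same formula defines an injective map on the $\overline{\mathbb Q}$-span of $C$, which contains $\mathfrak t$. Therefore
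$$\mathfrak t=\Big\{\sum_{b<m}x_b\theta^b:\ \sum_{a,b}n_ad_ax_b\,\theta_a^b=0\ \text{ for all } n\in Y^\perp\Big\}.$$
Lemma A.1 gives the rational linear relations among the numbers $\theta_a^b$. With $n$ ranging over a basis of $Y^\perp$, the displayed condition becomes a rational linear system in the $x_b$. Since $\mathfrak t$ has a rational basis, solving the system gives $\mathfrak t$. This proves Theorem 2.1 when $A$ is semisimple.

### 3.4 The Unipotent Radical

Now let $A$ be arbitrary. Its radical is $J=\{X\in A:\operatorname{tr}(XA)=0\}$. Each space $J^i\mathbb Q^d$ has a basis among the products of $i$ basis elements of $J$ with a unit vector. After a change of basis computed in polynomial time (compare [2]), we may thus assume that
$$\mathbb Q^d=Q_0\oplus\dots\oplus Q_{d-1},\qquad J^i\mathbb Q^d=Q_i\oplus\dots\oplus Q_{d-1},$$
where the $Q_i$ are possibly zero coordinate subspaces.

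Let $E_j$ be the space of matrices that map each $Q_i$ into $Q_{i+j}$, and put $F_j=\bigoplus_{i\ge j}E_i$. Then $A\subseteq F_0$, $F_iF_j\subseteq F_{i+j}$, and $F_d=0$. The projection $\sigma:F_0\to E_0$ is an algebra homomorphism. Its kernel on $A$ is a nilpotent ideal containing $J$, and so equals $J$.

Consequently the matrices $r_i:=\sigma(M_i)$ generate a group with semisimple span. The closure of this group is the reductive group $R:=\sigma(G)$. We compute its Lie algebra $\mathfrak r$ by Sections 3.2 and 3.3.

The unipotent radical of $G$ is $U=G\cap(I+F_1)$, with Lie algebra $\mathfrak u=\mathfrak g\cap F_1$. We approximate $\mathfrak u$ by the computable nilpotent Lie algebra
$$\mathfrak n:=\mathfrak l\cap F_1,$$
where $\mathfrak l$ is formed from the original group $\Gamma$.

**Lemma 3.6.** $[\mathfrak n,\mathfrak n]\subseteq\mathfrak u\subseteq\mathfrak n$.

*Proof.* The second inclusion follows from $\mathfrak g\subseteq\mathfrak l$. Both $\mathfrak g$ and $\mathfrak n$ are ideals of $\mathfrak l$, so $[\mathfrak g,\mathfrak n]\subseteq\mathfrak g\cap\mathfrak n=\mathfrak u$. Hence $G^\circ$ acts trivially on $\mathfrak n/\mathfrak u$. By Maschke's theorem, this quotient is a sum of simple modules.

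Each such module $\mathfrak a$ is an ideal of $\mathfrak n/\mathfrak u$ by Lemma 3.2. By nilpotence, $[\mathfrak n/\mathfrak u,\mathfrak a]$ is a proper submodule of $\mathfrak a$, and is therefore zero. Thus $\mathfrak n/\mathfrak u$ is abelian. ∎

Put $N=\exp\mathfrak n$ and $H=NG$. Since $G$ normalises $N$ and $U\subseteq N$, the set $H$ is an algebraic group with $\sigma(H)=R$ and $H\cap(I+F_1)=N$. The next lemma computes a Levi decomposition of $H$.

**Lemma 3.7.** *In polynomial time one can compute rational matrices $c\in I+F_1$ and $X_1,\dots,X_k\in\mathfrak n$ such that*
$$\exp(X_i)\,M_i\,c=c\,r_i\qquad(1\le i\le k).\tag{1}$$

*Proof.* Choose a decomposition $\mathfrak n=\bigoplus_{j\ge1}\mathfrak n_j$ with $\mathfrak n\cap F_j=\bigoplus_{i\ge j}\mathfrak n_i$. Let $z_j$ be the vector of unknowns listing the $E_j$-component of $c$ and the $\mathfrak n_j$-components of the $X_i$. Give these unknowns weight $j$.

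When (1) is expanded, a monomial of weight $w$ has its coefficient in $F_w$. The $E_0$-component of (1) holds automatically. For $j\ge1$, the $E_j$-component has the form
$$\Lambda_jz_j=\Psi_j(z_1,\dots,z_{j-1}).\tag{2}$$
Here $\Lambda_j$ is a rational matrix independent of the unknowns, and all monomials of $\Psi_j$ have weight at most $j$.

*Solvability.* We show that any solution $(c,X_1,\dots,X_k)$ of (1) modulo $F_j$ agrees in $z_1,\dots,z_{j-1}$ with an exact solution over $\overline{\mathbb Q}$. Consider the algebraic group
$$H'=c^{-1}Hc\ \cap\ (I+F_j)R.$$
It contains $c^{-1}\exp(X_i)M_ic$, which is congruent to $r_i$ modulo $F_j$. Hence $\sigma(H')=R$, and a Levi subgroup of $H'$ maps onto $R$.

Apply (G3) in the group $(I+F_j)\rtimes R$. It shows that this Levi subgroup is $c'Rc'^{-1}$ for some $c'\in I+F_j$. The element $(cc')r_i(cc')^{-1}$ then lies in $H$ and is congruent to $\exp(X_i)M_i$ modulo $F_j$. It therefore equals $n_i\exp(X_i)M_i$ for some $n_i\in N\cap(I+F_j)$.

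Write $n_i\exp(X_i)=\exp(X_i')$ with $X_i'\in\mathfrak n$. Then $(cc',X_1',\dots,X_k')$ solves (1), with $cc'\equiv c$ and $X_i'\equiv X_i$ modulo $F_j$, as required.

Thus (2) is solvable for every choice of solutions at the earlier levels. Compute rational matrices $\Lambda_j^+$ with $\Lambda_j\Lambda_j^+\Lambda_j=\Lambda_j$, and successively set
$$z_j:=\Lambda_j^+\Psi_j(z_1,\dots,z_{j-1}),\qquad j=1,\dots,d-1.$$
This solves (1). Each $\Psi_j$ is evaluated by matrix arithmetic, without expanding it.

*Bit size.* Each side of (1) is a sum of at most $d$ products of at most $d+1$ matrices. The entries of these matrices are affine forms in the unknowns, of polynomial bit size. Hence there is an integer $q$ of polynomial bit length with the following property. In every coordinate of every $\Lambda_j^+\Psi_j$, the coefficients have common denominator $q$, and their absolute values sum to at most $q$.

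We claim that $q^{2j-1}z_j$ is integral and $\|z_j\|_\infty\le q^{2j-1}$. Consider a monomial of $\Psi_j$ whose factors have weights $i_1,\dots,i_e$. These weights are less than $j$ and sum to at most $j$. Treating $e\le1$ and $e\ge2$ separately gives
$$\sum_{h=1}^e(2i_h-1)\le2j-2.$$
The claim follows by induction on $j$. Thus all $z_j$ have polynomial bit size. ∎

By (1), the group $R':=cRc^{-1}$ lies in $H$. Therefore $H=N\rtimes R'$, and its Lie algebra is
$$\mathfrak h=\mathfrak n\oplus c\,\mathfrak r\,c^{-1}.$$
Put $W=\mathfrak n/[\mathfrak n,\mathfrak n]$, and write $\bar X$ for the class of $X\in\mathfrak n$. By the Baker–Campbell–Hausdorff formula,
$$\rho(\exp(X)\,r):w\mapsto\mathrm{Ad}(r)w+\bar X\qquad(X\in\mathfrak n,\ r\in R')$$
defines an affine action of $H$ on $W$. Its differential is
$$d\rho(X+Z)=\begin{pmatrix}\mathrm{ad}(Z)|_W&\bar X\\0&0\end{pmatrix}\qquad(X\in\mathfrak n,\ Z\in c\,\mathfrak r\,c^{-1}).$$
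We can compute $\rho(M_i)$, because $M_i=\exp(-X_i)\cdot cr_ic^{-1}$.

**Claim 3.8.** $\mathfrak g=\{X\in\mathfrak h:\ d\rho(X)\in\operatorname{span}\rho(\Gamma)\}$.

*Proof.* The right-hand side contains $\mathfrak g$ by Lemma 3.1. Since $\mathfrak h=\mathfrak g+\mathfrak n$, it suffices to show that every $X\in\mathfrak n$ with $[\bar X]\in\operatorname{span}\rho(\Gamma)$ lies in $\mathfrak u$.

Write $G=U\rtimes R_G$. By (G3), $R_G$ is conjugate in $H$ to a subgroup of $R'$. As $R'$ fixes the origin of $W$, the group $R_G$ fixes some point $w$. By Lemma 3.6 we may form the $G$-stable subspace $W'=\mathfrak u/[\mathfrak n,\mathfrak n]$, and $U$ acts by translations along $W'$. Hence $G$ stabilises $w+W'$. Lemma 3.3 gives $\bar X\in W'$, that is, $X\in\mathfrak u$. ∎

### 3.5 Computational Complexity

*Proof of Theorem 2.1.* The algorithm has four stages.

1. Compute $A$, $J$, an adapted basis, and the matrices $r_i$.
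2. Compute $\mathfrak r$ by Sections 3.2 and 3.3.
3. Compute $\mathfrak n$, and then $c$ and the $X_i$ by Lemma 3.7.
4. Solve the linear system of Claim 3.8, and undo the change of basis.

Each stage composes a constant number of deterministic polynomial-time procedures, applied to polynomially many inputs. The iterations that build words, and the recursion in Lemma 3.7, have the polynomial size bounds established above. Hence the total running time is polynomial in $s$. ∎

## 4 Algebraic Closure of Linear Loops

We now turn the Lie algebra into equations for the invariant.

### 4.1 One-Parameter Subgroups

For $X=P\operatorname{diag}(a_1,\dots,a_d)P^{-1}$ with integer $a_i$, write $t^X=P\operatorname{diag}(t^{a_1},\dots,t^{a_d})P^{-1}$. Call a group *$B$-elementary* if it has one of the following forms:

- $\{\exp(tX):t\in\overline{\mathbb Q}\}$ with $X$ nilpotent;
- $\{t^X:t\ne0\}$ with all $|a_i|\le B$.

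Such a group is connected, with Lie algebra spanned by $X$. It therefore lies in $G^\circ$ exactly when $X\in\mathfrak g$.

**Lemma 4.1.** *There is an absolute constant $\kappa$ such that, for $B=s^{\kappa d^4}$, we have $[G:G^\circ]\le B$ and $G^\circ=\overline{H_1\cdots H_n}$ for some $B$-elementary groups $H_1,\dots,H_n$ with $n\le d^2$.*

*Proof.* The product of the denominators in the matrices $M_i^{\pm1}$ has $s^{O(1)}$ bits. Hence some odd prime $p\le s^{O(1)}$ does not divide it. Let $\Gamma_1$ be the kernel of reduction modulo $p$ on $\Gamma$. It has index at most $p^{d^2}$, and by Schreier's lemma it is generated by words of length at most $2p^{d^2}$.

Let $\gamma$ be one of these words. Its eigenvalues, and all products of their integer powers, satisfy $|\lambda-1|_p\le1/p$. A root of unity $\zeta\ne1$ satisfies $|\zeta-1|_p\ge p^{-1/(p-1)}>1/p$. Thus the eigenvalues generate a torsion-free group, and the semisimple part of $\gamma$ generates a dense subgroup of a torus $T$. By (G1), $\overline{\langle\gamma\rangle}$ is the product of $T$ and an elementary unipotent group.

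The eigenvalues lie in a field of degree at most $d!$ and have logarithmic height $s^{O(d^2)}$. By (A4), their lattice of multiplicative relations has generators with entries of magnitude $s^{O(d^3)}$. By Cramer's rule, the orthogonal complement of this lattice is spanned by integer vectors with entries of magnitude $s^{O(d^4)}$. The corresponding groups $\{t^X\}$ generate $T$.

Hence $\overline{\Gamma_1}$ is generated by $B$-elementary groups, and so is connected. Having finite index in $G$, it equals $G^\circ$. This bounds $[G:G^\circ]$.

Finally, suppose that the irreducible set $\overline{H_1\cdots H_j}$ is not yet $G^\circ$. Then it is not stable under right multiplication by one of these elementary groups. Appending that group increases the dimension, which can happen at most $d^2$ times. ∎

### 4.2 Computing the Strongest Algebraic Invariant

Say that $S$ *describes* a set if the set is the projection of $V(S)$ onto designated variables. We may write equations using arithmetic circuits, since naming the gates turns them into polynomially many quadratic equations.

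Descriptions of sets of matrices combine into a description of their product. If $S_1,\dots,S_e$ have disjoint auxiliary variables, then
$$\Big\{\sum_iu_i-1\Big\}\cup\{u_if:1\le i\le e,\ f\in S_i\}$$
describes the union of the corresponding sets, where the $u_i$ are new variables.

*Proof of Theorem 1.1.*

**Invertible updates.** Compute $\mathfrak g$ by Theorem 2.1. Then $\dim\overline{\mathcal O}=\dim G\boldsymbol\alpha=\dim\mathfrak g\boldsymbol\alpha$.

Take $b$ polynomial in $s$ with $2^b>B$. Let $\Xi$ be the union of the $(2^b-1)$-elementary subgroups of $G^\circ$. The unipotent ones consist of the matrices $g$ satisfying
$$X\in\mathfrak g,\qquad X^d=0,\qquad g=\sum_{j<d}X^j/j!.$$
The others consist of the matrices $g$ satisfying
$$X\in\mathfrak g,\quad PP'=I,\quad tt'=1,\quad X=P\operatorname{diag}(a_i)P',\quad g=P\operatorname{diag}(\tau_i)P',\tag{3}$$
where $\epsilon_{ij}^2=\epsilon_{ij}$, $\eta_{ij}^2=\eta_{ij}$, and
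$$a_i=\sum_{j<b}2^j(\epsilon_{ij}-\eta_{ij}),\qquad\tau_i=\prod_{j<b}\big(1-\epsilon_{ij}+\epsilon_{ij}t^{2^j}\big)\big(1-\eta_{ij}+\eta_{ij}(t')^{2^j}\big).$$
The condition $X\in\mathfrak g$ is linear, and the powers are obtained by repeated squaring. So we can describe $\Xi$ in polynomial time.

The product $H_1\cdots H_n$ of Lemma 4.1 is constructible and dense in $G^\circ$, so its square is $G^\circ$. Since $I\in\Xi\subseteq G^\circ$, we obtain $G^\circ=\Xi^{2d^2}$.

For the other components, consider sequences $Z_0=I,Z_1,\dots,Z_e$ in which each $Z_j$ with $j\ge1$ is a generator, a product of two earlier terms, or the inverse of an earlier term. The set $\Sigma\subseteq\Gamma$ of possible values of $Z_e$ has a description of size polynomial in $e$ and $s$. Apply (A5) to $G/G^\circ$. For a suitable $e=O(\log^2B)$, the set $\Sigma$ meets every coset of $G^\circ$.

We can therefore describe
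$$G\boldsymbol\alpha=\Sigma\,\Xi^{2d^2}\boldsymbol\alpha$$
in polynomial time. This set lies between $\mathcal O$ and $\overline{\mathcal O}$.

**A single update $M$.** The closure $\overline{\mathcal O}$ consists of the points $\boldsymbol\alpha,\dots,M^{d-1}\boldsymbol\alpha$ and the orbit closure of $M^d\boldsymbol\alpha$. If $M^d\boldsymbol\alpha=0$, we list the orbit. Otherwise $M$ is invertible on the span of the orbit of $M^d\boldsymbol\alpha$. Restricting to that span, we may assume that $M$ is invertible and that the orbit of $\boldsymbol\alpha$ spans $\mathbb Q^d$. As $\Sigma$ is finite, $\overline{\mathcal O}=\Sigma\cdot\overline{G^\circ\boldsymbol\alpha}$. It remains to describe $\overline{G^\circ\boldsymbol\alpha}$ exactly.

By (A2), compute the Jordan decomposition $M=M_{\rm s}\exp(L)$, with $M_{\rm s}$ semisimple and $L$ nilpotent. Then $G^\circ=T\cdot\{\exp(tL)\}$, where $T$ is the identity component of $\overline{\langle M_{\rm s}\rangle}$.

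Write $\boldsymbol\alpha=\sum_\lambda\boldsymbol\alpha_\lambda$ as a sum of eigenvectors of $M_{\rm s}$ for distinct eigenvalues. The nonzero vectors $L^j\boldsymbol\alpha_\lambda$ form a basis, in which $T$ is diagonal. Let $E$ be the matrix that multiplies $L^j\boldsymbol\alpha_\lambda$ by $j$. We compute it as the unique solution of the rational linear system
$$E\,L^jM_{\rm s}^i\boldsymbol\alpha=j\,L^jM_{\rm s}^i\boldsymbol\alpha\qquad(0\le i,j<d).$$

Put $\boldsymbol\beta=\exp(L)\boldsymbol\alpha$ and $T'=T\cdot\{t^E:t\neq0\}$. Since $t^E\boldsymbol\beta=\exp(tL)\boldsymbol\alpha$, the set $T'\boldsymbol\beta$ is dense in $G^\circ\boldsymbol\alpha$. All coordinates of $\boldsymbol\beta$ in the above basis are nonzero. Therefore
$$\overline{G^\circ\boldsymbol\alpha}=\overline{T'}\,\boldsymbol\beta,$$
where $\overline{T'}$ is the closure of $T'$ in the space of all matrices.

The Lie algebra $\mathfrak t'$ of $T'$ is spanned by $E$ and the Lie algebra of $T$, so it is computable by Theorem 2.1. By Lemma 4.1 applied to $M_{\rm s}$, it is spanned by integer diagonal matrices of polynomial bit size. The torus $T'$ is the product of at most $d$ of the corresponding groups $\{t^X\}$.

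By (G4), $\overline{T'}$ consists of the products $\tau\,0^X$, where $\tau\in T'$, the matrix $X\in\mathfrak t'$ has nonnegative integer eigenvalues, and $0^0=1$. The matrix $0^X$ depends only on the support of $X$. Prescribing that support gives a feasible rational linear program of polynomial size. After clearing denominators, we may thus take the eigenvalues of $X$ to have polynomially many bits.

Now use (3) with $\mathfrak t'$ in place of $\mathfrak g$, and with a sufficiently large polynomial $b$. The product of $d$ copies describes $T'$. One further copy, with all $\eta_{ij}=0$ and with $tt'=1$ replaced by $t=0$, describes the required matrices $0^X$. This describes $\overline{T'}$, and hence $\overline{\mathcal O}$. ∎

### 4.3 Equations in the Program Variables

*Proof of Proposition 2.2.* Suppose first that the updates are invertible. By Lemma 4.1, $\overline{G^\circ\boldsymbol\alpha}$ is the closure of the image of
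$$\phi(t_1,\dots,t_n)=h_1(t_1)\cdots h_n(t_n)\boldsymbol\alpha,$$
where $h_i$ parametrises $H_i$. We may assume $B\ge d$, so $(t_1\cdots t_n)^B\phi$ is a polynomial map of degree at most $2nB$.

The closure of the graph of $\phi$ is a component of the variety defined by the $d$ equations
$$(t_1\cdots t_n)^B(x_i-\phi_i)=0.$$
By (G5), $\overline{G^\circ\boldsymbol\alpha}$ has degree at most $(2nB+1)^d$. The set $\overline{\mathcal O}$ is a union of at most $B$ linear images of it, and so has degree at most $D=s^{O(d^5)}$. For a single singular update, the reduction in Section 4.2 gives the same bound. By (G5) again, $\overline{\mathcal O}$ is the zero set of the polynomials of degree at most $D$ that vanish on $\mathcal O$.

Let $\nu(\boldsymbol x)$ list the $m=\binom{D+d}{d}=s^{O(d^6)}$ monomials of degree at most $D$. Define $\hat M_i$ by $\nu(M_i\boldsymbol x)=\hat M_i\nu(\boldsymbol x)$. The span of $\nu(\mathcal O)$ is reached by words of length less than $m$. Hence the desired polynomials form the kernel of the positive semidefinite rational matrix
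$$K=\sum_{|w|<m}\nu(w\boldsymbol\alpha)\,\nu(w\boldsymbol\alpha)^{\mathsf T}.$$
As in Tzeng's equivalence test [23], the vector of entries of $K$ is
$$\sum_{j<m}\Big(\sum_i\hat M_i\otimes\hat M_i\Big)^j\big(\nu(\boldsymbol\alpha)\otimes\nu(\boldsymbol\alpha)\big).$$

The entries of $\hat M_i$ are coefficients of products of linear forms, which Kronecker substitution turns into univariate products. The whole computation thus consists of a constant number of rounds of the operations in (A6), on data of size $s^{O(d^6)}$. It can be performed in time $s^{O(d^6)}$. It can also be performed in space polylogarithmic in that size, which is polynomial in $s$. ∎

## 5 Worked Examples

The first example shows that the closures of the individual updates need not reveal anything about $\mathfrak g$.

**Example 5.1.** Consider
$$M_1=\begin{pmatrix}0&2\\ \tfrac12&0\end{pmatrix},\qquad M_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\boldsymbol\alpha=\begin{pmatrix}1\\1\end{pmatrix}.$$
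Both updates have order two, and $A$ is the full matrix algebra. The diagonal matrices form a $\Gamma$-stable space, so $\mathfrak l$ normalises this space and is itself diagonal. Moreover, $I\in\mathfrak l$ and
$$\mathrm{Ad}(M_1M_2)-\mathrm{Ad}(M_2M_1)=\tfrac{15}{8}\,\mathrm{ad}(\operatorname{diag}(1,-1)).$$
Thus $\mathfrak l=\mathfrak z=C$ is the space of all diagonal matrices.

With $\psi=\log_2$, the updates induce the affine maps
$$(w_1,w_2)\mapsto(w_2+1,w_1-1)\qquad\text{and}\qquad(w_1,w_2)\mapsto(w_2,w_1).$$
Both preserve the line $w_1+w_2=0$, and their difference is $[(1,-1)]$. Hence $\mathfrak g$ is spanned by $\operatorname{diag}(1,-1)$, and $\overline{\mathcal O}=V(x_1x_2-1)$. ◀

The second example shows that the degree and output size in Proposition 2.2 must grow exponentially with $d$, even for simple loops.

**Example 5.2.** Let $d\ge2$, let $p_1,\dots,p_{d-1}$ be the first primes, and put
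$$\lambda_1=p_1,\qquad\lambda_i=p_i/p_{i-1}^2\ \ (1<i<d),\qquad\lambda_d=p_{d-1}^{-2}.$$
The lattice of multiplicative relations is generated by $(2^{d-1},\dots,2,1)$. Let $M$ multiply the coordinates $x_1+x_2,x_2,\dots,x_d$ by $\lambda_1,\dots,\lambda_d$ respectively, and let $\boldsymbol\alpha=(0,1,\dots,1)$. The orbit closure is the hypersurface defined by the irreducible polynomial
$$(x_1+x_2)^{2^{d-1}}x_2^{2^{d-2}}\cdots x_d-1.$$
The top-degree part of any nonzero multiple has the root $x_1=-x_2$ with multiplicity at least $2^{d-1}$. In characteristic zero, a nonzero root of a polynomial with $e$ terms has multiplicity less than $e$. So every nonzero polynomial vanishing on the orbit has more than $2^{d-1}$ monomials. ◀

## 6 Further Discussion

**Components and Limit Points.** Theorem 1.1 describes all components of $G$ at once. It does not count them, nor does it give a polynomial-time test for membership of a point in $\overline{\mathcal O}$. For $k\ge2$ the described set is $G\boldsymbol\alpha$, which determines the invariant but need not be closed. We do not know whether its limit points can be included with a system of polynomial size.

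**Several Singular Updates.** Our arguments use the group structure throughout, and do not cover several updates of which some are singular. For the closure of a finitely generated matrix monoid, no elementary upper bound is known [2]. Lemma 4.1 and Theorem 2.1 may be useful there, since the algorithm of [15] relies on computing group closures.

## A Extended Background

### A.1 Algebraic Groups and Varieties

All statements are in characteristic zero. Reductive groups may be disconnected.

**(G1)** [5] The closure in $\mathrm{GL}_d$ of a monoid of invertible matrices is a group. For connected algebraic subgroups, inclusion is equivalent to inclusion of Lie algebras. Passing to Lie algebras commutes with images and kernels of morphisms. The exponential identifies Lie algebras of nilpotent matrices with unipotent groups. If $\gamma=\gamma_{\rm s}\exp(L)$ is the Jordan decomposition, then $\overline{\langle\gamma\rangle}=\overline{\langle\gamma_{\rm s}\rangle}\cdot\{\exp(tL)\}$.

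**(G2)** [19] A group with a faithful semisimple representation is reductive. All algebraic representations of a reductive group are semisimple.

**(G3)** [19] An algebraic group with unipotent radical $U$ has the form $U\rtimes R$ for a reductive subgroup $R$, called a Levi subgroup. Every reductive subgroup is conjugate by an element of $U$ to a subgroup of $R$.

**(G4)** [8, Chapter 3] Let $T$ be a torus of diagonal matrices. Its closure in the space of all matrices consists of the products $\tau\cdot\lim_{t\to0}t^X$, where $\tau\in T$ and $X\in\operatorname{Lie}(T)$ has nonnegative integer entries.

**(G5)** [14] Define the degree of an affine variety as the sum of the degrees of its components. A variety defined by $e$ equations of degree at most $D$ has degree at most $D^e$. Taking the closure of a linear image does not increase the degree. A variety of degree at most $D$ is the zero set of polynomials of degree at most $D$.

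### A.2 Algorithms and Bounds

All algorithms below are deterministic.

**(A1)** [3] Finiteness of a finitely generated subgroup of $\mathrm{GL}_n(\mathbb Q)$ is decidable in polynomial time.

**(A2)** [17] For a finite-dimensional commutative $\mathbb Q$-algebra, one can compute in polynomial time its primitive idempotents and the Jordan decomposition of any element. If the algebra has no nonzero nilpotents, one can also compute a single generator in polynomial time.

**(A3)** [13, 16, 17] Given a number field, one can factor univariate polynomials over it in polynomial time. Given nonzero elements of the field, one can compute generators for their lattice of multiplicative relations in polynomial time.

**(A4)** [18] Suppose that $n$ nonzero algebraic numbers lie in a field of degree at most $D$ and have absolute logarithmic height at most $h$, with $h\ge1$. Their lattice of multiplicative relations is generated by vectors with entries of magnitude $(2nDh)^{O(n)}$.

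**(A5)** [4] Every element of a finite group of order $n\ge2$ can be obtained from any generating set by a straight-line program of $O(\log^2n)$ multiplications and inversions.

**(A6)** [6] Over $\mathbb Q$, iterated sums and products of matrices or of univariate polynomials, and bases of kernels, are computable in uniform NC. In particular, they are computable in polynomial time, and also in polylogarithmic space.

### A.3 Relations Between Algebraic Numbers

The following lemma avoids computing in a compositum, whose degree may be exponential. It is essentially the result of Combot [7], and we claim no novelty for it. We include a proof of the form we need, using the interpretation of field norms as orthogonal projections from [11]. Algebraic numbers are given by dense minimal polynomials and isolating discs.

**Lemma A.1.** *Given algebraic numbers $\mu_1,\dots,\mu_n$, one can compute in polynomial time a basis of $\{a\in\mathbb Q^n:\sum_ia_i\mu_i=0\}$. If the $\mu_i$ are nonzero, the same holds for the $\mathbb Q$-span of $\{a\in\mathbb Z^n:\prod_i\mu_i^{a_i}=1\}$.*

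*Proof.* Let $\Omega$ be a finite Galois extension of $\mathbb Q$ containing the $\mu_i$. It is used only in the analysis. We work in the rational vector space $\Omega$ in the first case. In the second case we work in $\Omega^\times\otimes\mathbb Q$, written additively. In both cases we seek the vectors $a\in\mathbb Q^n$ for which $x=\sum_ia_i\mu_i$ is zero.

The conjugates of the $\mu_i$ span a finite-dimensional space, which carries a Galois-invariant positive definite form. Let $P_j$ be the average over $\operatorname{Gal}(\Omega/\mathbb Q(\mu_j))$. It is self-adjoint and fixes $\mu_j$. If $P_jx=0$ for all $j$, then
$$\langle x,x\rangle=\sum_ja_j\langle x,P_j\mu_j\rangle=\sum_ja_j\langle P_jx,\mu_j\rangle=0.$$
Thus $x=0$ if and only if $P_jx=0$ for every $j$.

Factor the minimal polynomial of $\mu_i$ over $\mathbb Q(\mu_j)$ by (A3). Select the factor that vanishes at $\mu_i$, which takes polynomial numerical precision by root separation. Let $n_{ij}$ be the degree of this factor. Let $\nu_{ij}\in\mathbb Q(\mu_j)$ be the sum of its roots in the first case, and their product in the second. Then $\nu_{ij}$ can be read from the coefficients, and $P_j\mu_i=\nu_{ij}/n_{ij}$ in additive notation.

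The condition $P_jx=0$ now says that $(a_i/n_{ij})_i$ is a relation among $\nu_{1j},\dots,\nu_{nj}$, all of which lie in the single field $\mathbb Q(\mu_j)$. We find these relations by linear algebra in the first case and by (A3) in the second. Intersecting the resulting spaces over all $j$ completes the computation. ∎
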